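\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}

\title{The Loebl--Koml\'os--S\'os conjecture for large skew trees, with the exact threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The skew version of the Loebl--Koml\'os--S\'os conjecture states that a graph of order $n$ with at least $rn$ vertices of degree at least $k$ contains every tree with at most $k$ edges whose smaller colour class has at most $r(k+1)$ vertices.

We prove this for every fixed $r<1/2$ and all large $k$, with no restriction on $n$ or on the degrees of the tree. We also find the exact threshold. If the smaller class has $a$ vertices, where $\eps k\le a\le(1/2-\eps)k$, then more than $(a-1)n/k$ vertices of degree at least $k$ suffice, and this bound cannot be lowered.
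\end{abstract}

\section{Introduction}

A conjecture of Loebl, extended by Koml\'os and S\'os, says that a large median degree forces all trees of the corresponding size.

\begin{conjecture}[Loebl--Koml\'os--S\'os~\cite{EFLS}]\label{LKS}
A graph of order $n$ with at least $n/2$ vertices of degree at least $k$ contains every tree with at most $k$ edges.
\end{conjecture}

Piguet and Stein~\cite{PS5} proved this for trees of diameter at most $5$ and for some caterpillars. For large $n$, Zhao~\cite{Z} settled the case $k=n/2$, and Cooley~\cite{C} and Hladk\'y and Piguet~\cite{HP} settled the case that $k$ is linear in~$n$. Approximate versions had been found in~\cite{AKS,PS}. For large $k$ and arbitrary $n$, an approximate version is due to Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi~\cite{six}. The related Erd\H os--S\'os conjecture on the average degree has recently been proved (see~\cite{RS}), but we shall not need it.

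The usual examples showing that about $n/2$ vertices of large degree are necessary involve trees with almost equal colour classes. Simonovits asked whether fewer suffice for other trees, and this led to the following conjecture.

\begin{conjecture}[Klimo\v sov\'a, Piguet, Rozho\v n~\cite{KPR}]\label{skew}
Let $0<r\le1/2$. A graph of order $n$ with at least $rn$ vertices of degree at least $k$ contains every tree with at most $k$ edges that has a colour class of size at most $r(k+1)$.
\end{conjecture}

In~\cite{KPR} this is proved for large $k$ linear in $n$, with degree $(1+\eta)k$ in place of~$k$, and it is reported to hold for paths and for trees of diameter at most~$5$. Pokrovskiy~\cite{P} obtained an approximate version for trees of bounded degree in sparse graphs. Our main result is exact, and restricts neither the order of the graph nor the degrees of the tree.

\begin{thm}\label{main}
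For every $\eps>0$ there is a $k_0$ with the following property. Let $T$ be a tree with $k\ge k_0$ edges and colour classes $X,Y$, where $\eps k\le|X|\le|Y|$ and $Y$ contains at least $\eps k$ leaves. If a graph $G$ of order $n$ has more than
\[
\frac{|X|-1}{k}\,n
\]
vertices of degree at least $k$, then $T$ is a subgraph of $G$.
\end{thm}

The bound is best possible for each value of $|X|\le k/2$, as we show in Section~\ref{bounds}. Since $Y$ always contains more than $|Y|-|X|$ leaves, the condition on the leaves is automatic for skew trees.

\begin{corollary}\label{cor}
For every $r<1/2$ there is a $k_0$ such that Conjecture~\ref{skew} holds for all $k\ge k_0$ and all $n$.
\end{corollary}

Theorem~\ref{main} also covers balanced trees with many leaves. It does not cover nearly balanced trees whose larger class has few leaves. So we do not obtain the case $r=1/2$, which is Conjecture~\ref{LKS}.

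The idea of the proof is to give each vertex of $G$ a \emph{surplus}, so that the hypothesis on $G$ makes the average surplus positive. If the branching vertices of $T$ are placed on vertices whose total surplus is clearly positive, then $T$ can be embedded greedily, using the vertices of low degree first. If the surpluses are close to zero, the same procedure fails only near a copy of the extremal graph. There we argue exactly.

The division of a tree into seeds and shrubs goes back to~\cite{AKS,PS,six}, and the separate treatment of nearly extremal graphs to~\cite{Z,C,HP}. The distinction between a dense and a sparse case in Section~\ref{long} is in the spirit of~\cite{six,P}. No result from these papers is used, nor is the regularity lemma.

\section{Notation}

Throughout, $T$ has $k$ edges and colour classes $X,Y$ of sizes $a\le b$, so $a+b=k+1$. A leaf of $T$ in $Y$ is a \emph{$Y$-leaf}. Deleting all $Y$-leaves gives the tree $T_0$, and we put $\beta:=|Y\cap V(T_0)|$. Note that $\beta<a$.

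The letter $L$ denotes a set of vertices of degree at least $k$ in $G$, and $S:=V(G)\setminus L$. We write $N_U(v):=N(v)\cap U$ and $d(v):=|N_L(v)|$. A leaf whose neighbour is mapped to $L$ can always be embedded at the very end. We shall therefore omit such $Y$-leaves from our embeddings.

If $T\not\subseteq G$, then every set $B$ spans at most $k|B|$ edges. Moreover, if each vertex of a set $A\subseteq L$ has at least $0.6k$ neighbours in $B$, then
\begin{equation}\label{hub}
|A|\le6|B|\quad\text{and}\quad\sum_{x\in A}|N_B(x)|\le5k|B|.
\end{equation}
Indeed, the bipartite graph between $A\setminus B$ and $B$ has no subgraph of minimum degree $a$, as this would contain $T_0$ with $X$ in $L$. So it has at most $\frac k2(|A\setminus B|+|B|)$ edges, and hence at most $3k|B|$.

From Section~\ref{thin} on we assume that Theorem~\ref{main} fails for some $\eps$, and we fix a sequence of counterexamples $(T,G)$ with $k\to\infty$. Asymptotic notation refers to this sequence, and constants may depend on it. We pass to subsequences without comment, so that the bounded quantities we consider converge. A statement proved for all sequences of vertices holds uniformly, as one sees by taking the worst vertex for each~$k$.

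A parameter tends to $0$ or $\infty$ \emph{slowly} if it does so slowly enough for the estimates that hold for each fixed value to remain valid. \emph{Almost all} means all but a proportion $o(1)$, and $A\approx B$ means $|A\triangle B|=o(k)$. We omit roundings that do not matter.

\section{Discussion of the bounds}\label{bounds}

Let $2\le a\le k/2$. Join a vertex $y$ to $a$ vertices, and attach $k-a$ leaves to these, at least one to each. The resulting tree $T$ has $|X|=a$ and at least $k/2$ leaves in~$Y$.

Join a clique of order $a-1$ completely to an independent set of order $k-a+1$. Take two copies of this graph, and add a perfect matching between the two cliques. (This modifies the examples in~\cite{PS5,KPR}.) The resulting graph $G$ has $n=2k$ vertices, and exactly $(a-1)n/k$ of them have degree $k$.

In an embedding of $T$, the image of $y$ has to lie in one of the cliques, since the other vertices have degree $a-1$. Now $T-y$ contains $a$ disjoint edges, each with an end adjacent to $y$. Each of them must use another vertex of that clique, or the matching partner of the image of $y$. There are only $a-1$ such vertices. So $T\not\subseteq G$, and the bound in Theorem~\ref{main} is sharp.

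\begin{proof}[Proof of Corollary~\ref{cor}]
Adding $Y$-leaves, we may assume that $T$ has exactly $k$ edges, and $a\le r(k+1)$. Then $rn>(a-1)n/k$, and there are at least $(1-2r)k$ leaves in~$Y$. So Theorem~\ref{main} applies if $a\ge rk/4$. Otherwise, consider the adjacent pairs $(x,v)$ with $\deg(x)\ge k$. They form a bipartite graph with at most $2n$ vertices and at least $rkn$ edges. It has a subgraph of minimum degree at least $rk/2>|V(T_0)|$, in which we embed $T_0$ greedily.
\end{proof}

\section{Thin trees}\label{thin}

We first deal with trees in which almost all of $Y$ consists of leaves.

\begin{lemma}\label{thick}
We have $\beta=\Omega(k)$.
\end{lemma}

\begin{proof}
Suppose that $\beta=o(k)$, and put $t:=4\beta$. Let $L$ consist of all vertices of degree at least $k$. We may assume that every edge has an end in $L$ of degree exactly $k$. Put $\ex(v):=d(v)-(a-1)$, and let $E$ be the sum of the positive values of $\ex$. Since $\sum_vd(v)\ge k|L|>(a-1)n$, the negative values sum to more than $-E$.

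For $m=o(k)$, let $n_m$ be the number of vertices with $\ex\le-m$. Take the bipartite graph between $L$ and $\{v\in S:\ex(v)>-m\}$, and repeatedly delete vertices of degree less than $t$. Call the result $H_m$, and put $B:=L\setminus V(H_m)$.

At most $4E/k$ vertices $x\in L$ have $d(x)\ge3k/4$, and at most $4n_m$ have $k/8$ neighbours with $\ex\le-m$. Every other vertex of $B$ lost at least $k/9$ neighbours before it was deleted. At most $2k|B|/a$ vertices of $S$ were deleted, as each has at least $a/2$ neighbours in $B$, and each of them had fewer than $t$ neighbours left at that time. So these other vertices number $o(|B|)$, and
\begin{equation}\label{core}
|L\setminus V(H_m)|\le5n_m+5E/k.
\end{equation}

Put $K:=100/\eps$, and let $M$ be the least power of two with $M\ge Kt$. For $x\in L$, let $m(x)$ be the least $m\in\{1,2,4,\dots,M\}$ with $x\in V(H_m)$, or $M$ if there is none. Put $j(x):=\lfloor m(x)/K\rfloor$. By~\eqref{core},
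\[
K\sum_{x\in L}j(x)\le\sum_{m=2,4,\dots,M}m\,(5n_{m/2}+5E/k)\le21E.
\]

Give each adjacent pair $(x,z)$ with $x\in L$ and $\ex(z)>0$ the value $\ex(z)/d(z)\le\min\{1,\ex(z)/a\}$. The total value is $E$. We delete pairs in three steps.

First, for each $z$ we delete the $t$ pairs with the smallest $m(x)$. This costs $o(E)$. Second, we delete the pairs with $\ex(z)\le j(x)$. This costs at most $\sum j(x)/\eps+o(E)$, because the degrees larger than $k$ in $L$ sum to at most $2E$. Third, for each $m$ we view the pairs with $m(x)=m$ as a bipartite graph, and repeatedly delete vertices of degree at most $\lfloor m/K\rfloor$. This costs at most $\sum j(x)+o(E)$.

The total cost is less than $E$. So for some $m$, with $j:=\lfloor m/K\rfloor$, we are left with a bipartite graph $H$ of minimum degree at least $j+1$, in which every $z$ has $d(z)\ge a+j$.

Let $T_{00}$ be $T_0$ without its leaves. It has fewer than $2\beta$ vertices. If $m=M$, put $T':=T_{00}$. Otherwise $j<t$. We then cut a closed walk through $T_{00}$ into at most $8\beta/(j+1)$ segments with at most $j+1$ vertices. One of these spans a subtree $T'$ that is adjacent to at least $(a-\beta)(j+1)/(8\beta)>m+j+1$ leaves of~$T_0$.

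Embed $T'$ in $H$, with $X$ on the side of the vertices $x$. If $m<M$, embed the rest of $T_{00}$ in $H_m$. This is possible because, by the first step, each $z$ has $t$ neighbours in $L\cap V(H_m)$. Only vertices of $T'$ can occupy $L$ without belonging to~$X$.

Next embed the leaves of $T_0$ not adjacent to $T'$. Their parents have $d\ge a-m$, and fewer vertices of $L$ than this are used. Finally embed those adjacent to $T'$. Their parents have $d\ge a+j$, and at most $a-1+j$ other vertices of $L$ are used. Thus $T\subseteq G$, a contradiction.
\end{proof}

\section{Preparing the tree and the graph}

\subsection{Seeds and shrubs}

For $\gamma<1/3$, let $w_\gamma(v)$ be the total order of the components of $T-v$ that have order at most $\gamma k$. For different vertices with $w_\gamma>\gamma k$, these components are disjoint and contain no such vertex. Let $w_i$ be the limit of the $i$th largest value of $w_\gamma/k$, as first $k\to\infty$ and then $\gamma\to0$. Then $\sum w_i\le1$.

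Now let $\gamma\to0$ slowly, and let $J\to\infty$ still more slowly. We may slow $J$ down further whenever necessary. For each $i\le J$ with $w_i>0$, the vertex with the $i$th largest value of $w_\gamma$ is the \emph{seed} $i$. It is an \emph{$X$-seed} or a \emph{$Y$-seed}, according to its class. Its components of order at most $\gamma k$ are its \emph{shrubs}, rooted at its neighbours. Deleting all shrubs from $T$ leaves a tree $T_1$.

\begin{lemma}\label{balls}
\emph{(a)} For every $v\in V(T_1)$, any family of components of $T_1-v$ of order $o(k)$ has total order $o(k)$.

\emph{(b)} Any $J^2$ balls of radius $10$ in $T_1$ together contain $o(k)$ vertices.
\end{lemma}

\begin{proof}
Suppose the total order in (a) is at least $ck$. Vertices other than seeds have $w_\gamma=o(k)$. So $w_{\gamma'}(v)\ge w_\gamma(v)+ck-o(k)$ for every fixed $\gamma'$, while $w_{\gamma'}\ge w_\gamma$ everywhere. Comparing the $i+1$ largest values of $w_{\gamma'}$ with the $i$ largest values of $w_\gamma$, we get $w_{i+1}\ge c$ for all $i$, which is impossible.

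By (a) and induction on the radius, each ball of bounded radius in $T_1$ has $o(k)$ vertices. Hence for fixed $J$ the union in (b) would have order at most $(\sum_{i>J}w_i+o(1))k$. So (b) holds if $J$ grows slowly.
\end{proof}

Let $a_i$ and $b_i$ be the numbers of vertices of $X$ and $Y$ in the shrubs of seed $i$. Let $a_0$ and $b_0$ be these numbers for $T_1$. Put $\alpha_i:=\lim a_i/a$, so that $\sum_{i\ge0}\alpha_i=1$. Seed $i$ is \emph{major} if $\alpha_i>0$.

If $\alpha_0>0$, then in one part of Section~\ref{long} we shall cut almost all of $T_1$ into trees of order $o(k)$, and treat these as the shrubs of an additional major $X$-seed~$0$. Let $\alpha_Y$ be the sum of the $\alpha_i$ over the $Y$-seeds, and put $\alpha_X:=1-\alpha_Y$.

If the shrubs of some major $X$-seed, possibly seed $0$, contain $\Omega(k)$ $Y$-leaves, we fix one such seed and call it $*$. We then choose a constant $\eps'\in(0,\eps/2]$ such that they contain at least $\eps'k$ $Y$-leaves and $a_*\ge\eps'k$. Otherwise we put $\eps':=\eps/2$. Finally, we fix constants $\eps'\gg\sigma\gg\delta>0$, and put
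\[
D:=\delta k,\qquad\kappa:=\frac k{a-1},\qquad b':=b-\frac{\eps'k}2.
\]

\subsection{A minimal counterexample}

Let $\varphi(v):=\min\{1,d(v)/D\}$. The \emph{weight} of $v$ is $\varphi(v)$ if $v\in S$, and $1-\sigma+\sigma\varphi(v)$ if $v\in L$. If $L$ consists of all vertices of degree at least $k$, the total weight is at most $n<\kappa|L|$. We replace $G$ by a subgraph, and $L$ by a set of vertices of degree at least $k$ in it, so that the total weight is less than $\kappa|L|$ and $|L|+|E(G)|$ is minimal.

Then every edge has an end in $L$ of degree exactly $k$. So $S$ is independent, and a vertex of degree greater than $k$ has all its neighbours in $L$. Moving vertices from $L$ to $S$ raises no weight, and by minimality, for $\emptyset\ne U\subseteq L$,
\begin{equation}\label{hall}
\text{moving $U$ to $S$ lowers the total weight by less than $\kappa|U|$.}
\end{equation}

Call $v$ \emph{heavy} if $d(v)\ge D$, and \emph{light} otherwise. For $x\in L$, let $\lambda_L(x)$ and $\lambda_S(x)$ count its light neighbours in $L$ and in $S$, and let $\lambda(x)$ be their sum. Taking $U=\{x\}$ in~\eqref{hall} gives
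\[
\lambda(x)<\kappa D/\sigma\le\sqrt\delta\,k.
\]
So a subtree of $T$ of order $o(k)$ can be embedded greedily, with $X$ in $L$ and $Y$ on heavy vertices. Let $G^\circ$ be $G$ without the light vertices of $S$. It has minimum degree at least $D$, and it has $O(|L|)$ vertices and $O(k|L|)$ edges.

\subsection{Surplus and cost}

An \emph{arc} is a pair $(x,y)$ whose \emph{tail} $x$ lies in $L$ and whose \emph{head} $y$ is a heavy neighbour of $x$. Let $k_x$ be the number of arcs with tail $x$. We use two distributions on the arcs: the uniform one, and the \emph{balanced} one, in which $(x,y)$ has probability proportional to $\min\{1,k/k_x\}$.

For $x\in L$, let $\pi(x)$ be the sum of $1/d(v)$ over all $v\in N_S(x)$ with $D\le d(v)\le k$. Let $\chi(x):=1$ if $x$ is light and $\pi(x)>1/4$, and $\chi(x):=0$ otherwise. Put
\[
p(x):=\frac{a-1}b\Big(\pi(x)-\sigma\chi(x)+\frac{\lambda_S(x)+\sigma\lambda_L(x)}D\Big).
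\]
The \emph{surplus} of a tail $x$ and the \emph{surplus} of a head $y$ are
\[
f(x):=\begin{cases}\frac k{k_x}(1-p(x))&\text{if }\deg(x)=k,\\1&\text{if }\deg(x)>k,\end{cases}
\qquad g(y):=1-\frac{a-1}{d(y)}.
\]
Both are bounded. Since $p(x)\ge\lambda(x)/k$, both are at most $1$.

\begin{lemma}\label{mean}
For either distribution, $\E f(x)>0$ and $\E g(y)>0$.
\end{lemma}

\begin{proof}
Let $n'$ be the number of heavy vertices. The total weight is at least $n'+\sigma\sum_x\lambda(x)/D$. Hence $(a-1)n'<\sum_x(k-\lambda(x))\le\sum_x\min\{k_x,k\}$, which gives $\E g>0$.

Let $B:=\{v\in S:d(v)>k\}$. A light vertex $x\in L$ with $\pi(x)\le1/4$ has at least $0.6k$ neighbours in $B$. By~\eqref{hub} there are at most $6|B|$ such vertices. As $B$ has weight $|B|$ and contributes nothing to $\pi$, the total weight is at least $|L|+\frac b{a-1}\sum_xp(x)$. Since $\kappa-1=b/(a-1)$, we get $\sum_x(1-p(x))>0$. Now $\E f>0$ follows, because $k(1-p(x))\le\min\{k_x,k\}$ for all $x$.
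\end{proof}

For $x\in L$, let $S^*(x)$ consist of the
\[
\min\big\{b',\ \max\{0,\,k-d(x)-\eps'k/2\}\big\}
\]
neighbours of $x$ in $S$ that have the largest degrees. They are all heavy. Put $\theta(x):=|S^*(x)|/b'$, and note that
\begin{equation}\label{room}
\min\{d(x),k\}\ge a-1+b'(1-\theta(x))\quad\text{if }\theta(x)<1.
\end{equation}
The \emph{cost} of $x$ is $t(x):=\frac a{b'}\sum1/d(v)$, where the sum is over all $v\in S^*(x)$ with $d(v)\le k$.

\begin{lemma}\label{cost}
We have $t(x)\le1-f(x)+o(1)$. If $f(x)=o(1)$ and $t(x)=1+o(1)$, then $d(x)=a+o(k)$, and almost all $v\in N_S(x)$ have $d(v)=a+o(k)$.
\end{lemma}

\begin{proof}
We may assume that $\theta>0$. Let $s$ be the number of heavy vertices in $N_S(x)$, so that $s\ge|S^*(x)|+\eps'k/4$. Then
\begin{equation}\label{two}
t\le a\theta\pi/s\quad\text{and}\quad\theta\le(s+\lambda_S)/b.
\end{equation}
If $x$ is light, then $s\ge(1+\eps/2)b$, and so $t\le\frac ab(\pi-2\sigma\chi)$. In all cases, therefore, $t\le\frac ab(\pi-\sigma\chi+\lambda_S\pi/s)$.

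Since $\pi/s\le1/D$, this gives $t\le p+o(1)$, which suffices if $p\ge1$. If $p\le2$, then $\pi\le2\kappa$ and $\pi/s\le1/(2D)$. Hence $t\le p-2\lambda/k+o(1)$. This suffices if $p<1$, because then $1-f\ge p-2\lambda/k$.

Now let $f=o(1)$ and $t=1+o(1)$. The above shows that $\lambda=o(k)$, that $x$ is heavy, and that both inequalities in~\eqref{two} are asymptotically tight. The second one forces $s=b+o(k)$. As $S^*(x)$ omits the $\Omega(k)$ neighbours that contribute most to $\pi$, the first one forces almost all contributions to be $(1+o(1))\pi/s=(1+o(1))/a$.
\end{proof}

\section{Embedding the shrubs}

A \emph{placement} assigns a vertex $z_i\in L$ to each $X$-seed and a heavy vertex $z_i$ to each $Y$-seed. Seed $0$ may be present or absent. The \emph{surplus} $s_i$ of seed $i$ is $f(z_i)$ or $g(z_i)$, respectively. Its \emph{cost} $t_i$ is $\lim t(z_i)$ or $\lim a/d(z_i)$, respectively. In both cases $0\le t_i\le1-\lim s_i$.

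A placement also specifies sets $N_i$. For a $Y$-seed, $N_i$ consists of $\min\{d(z_i),k\}$ neighbours of $z_i$ in $L$. For an $X$-seed, it consists of all neighbours of $z_i$ in $G^\circ$ if $\deg(z_i)=k$, and of $k$ neighbours otherwise. A set $F$ is \emph{negligible} if all but $o(k)$ vertices $v$ of each $N_i$ lie outside $F$ and have $o(\deg(v))$ neighbours in $F$. Sets of size $o(k)$ are negligible.

Finally, a placement specifies a negligible set $F$ of at most $k+1$ vertices, which count as used. It is \emph{successful} if the shrubs can be embedded disjointly in $G-F$, with the roots at seed $i$ in $N_i$. As always, $Y$-leaves whose neighbour lands in $L$ are omitted.

\begin{lemma}\label{step}
Let $A,B,Z\subseteq V(G^\circ)$ with $|A|,|Z|=O(k)$. Suppose that $\Omega(k)$ vertices of $A$ have $\Omega(k)$ neighbours in $B$. Then there is a bipartite subgraph of minimum degree $\Omega(k)$ with sides in $A$ and $B$, or some vertex of $A$ has $\Omega(k)$ neighbours in a subgraph of $G^\circ-(A\cup Z)$ of minimum degree $\Omega(k)$.
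\end{lemma}

\begin{proof}
Delete $A\cup Z$ from $G^\circ$, and then repeatedly delete vertices of degree less than $D/100$. Let $z:=|A\cup Z|$, and suppose that $l$ further vertices of $L$ and $s$ further vertices of $S$ are deleted.

The $l$ vertices span at most $lD/100$ edges. So half of them have $0.6k$ neighbours among the other $z+s$ deleted vertices, and $l\le12(z+s)$ by~\eqref{hub}. Each of the $s$ vertices has $D/2$ neighbours that were deleted earlier, and a vertex of $L$ has at most $k$ neighbours in $S$. So $sD/2\le kz+lD/100$. Together these give $l+s=O(k)$.

If the second alternative fails, there are thus $\Omega(k^2)$ edges between $A$ and $B$ inside a set of $O(k)$ vertices. This gives the first alternative.
\end{proof}

We use the lemma as follows. Let $\zeta\to0$ slowly, and put $N^*:=\bigcup N_i$. Let $Z$ consist of $N^*$, of all used or reserved vertices, and of all $u$ with $\sum_{v\in N_{N^*}(u)}1/\deg(v)\ge\zeta$. Since $|Z|/k$ grows slowly, the minimum degrees given by Lemma~\ref{step} exceed the order of any shrub. Suppose that $A\subseteq N_i$, and that
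\begin{equation}\label{sit}
\text{$\Omega(k)$ unused vertices of $A$ have $\Omega(k)$ unused neighbours in $B$.}
\end{equation}
Then we can embed a further shrub of seed $i$ \emph{between $A$ and $B$}. This means that its root goes to $A$, and either its levels alternate between $A$ and $B$, or all its other vertices go outside $Z$. In the second case we call these vertices \emph{remote}.

The remote vertices and $F$ together form a negligible set. A vertex outside this set is \emph{taken} if it is used or reserved, and only taken vertices need to be counted. The set $B$ will always have size $O(k)$, or contain all but $O(k)$ vertices of~$L$.

\begin{lemma}\label{embed}
A placement with $\sum\alpha_it_i<1$ is successful. In this sum we may omit the term of one $Y$-seed with $d(z_i)\ge a+\Omega(k)$.
\end{lemma}

\begin{proof}
Let the sum be less than $1-\eta$, and let $0<\xi\ll\eta,\delta$. Choose a finite set $I$ of major seeds, containing $0$ and $*$ if they are present, such that the other seeds have $\sum a_i\le\xi k$. A very small constant $\rho>0$ is chosen last.

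Divide the heavy vertices of $S$ into boundedly many classes. One class consists of those with $d>k$, and has \emph{level} $k$. In each other class, $d$ lies between the \emph{level} $l\ge D$ of the class and $(1+\eta/4)l$.

For an $X$-seed $i\in I$, put $\theta_i:=\lim\theta(z_i)$, but round this up to $1$ if it exceeds $1-\sqrt\xi$. Write $\theta_i=\sum_j\theta_{ij}$, in the limiting proportions in which $S^*(z_i)$ meets the classes $j$. Split the shrubs of $i$ into groups $(i,j)$ with shares $\theta_{ij}$, and a \emph{residual group} with share $1-\theta_i$. A random splitting gives each group its share, up to $o(k)$, of the vertices in $X$, of the $Y$-leaves, and of the $\beta_i$ other vertices in $Y$. Groups with share $0$ are ignored.

\smallskip\noindent\emph{Step 1.} For each group $(i,j)$, reserve $\theta_{ij}\beta_i+\rho k$ vertices of $S^*(z_i)$ in class $j$. We do this in increasing order of $\theta_{ij}$. It is possible because $\sum\beta_i\le\beta\le b-\eps k$, while at least $\theta_{ij}(\beta+\eps k/4)$ vertices are eligible.

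\smallskip\noindent\emph{Step 2.} Embed the shrubs of the seeds outside $I$, avoiding reserved vertices. For an $X$-seed, let $A$ consist of the heavy vertices of $N_i$, and let $B=L$. For a $Y$-seed, let $A=N_i$ and $B=V(G^\circ)$. At most $2\xi k$ vertices are taken in this step, so~\eqref{sit} holds throughout.

\smallskip\noindent\emph{Step 3.} Each group $(i,j)$ makes a \emph{claim} of size $\theta_{ij}a_i$ at the level of class $j$. Each $Y$-seed $i\in I$ makes a claim of size $a_i$ at level $|N_i|$. The ratios of size to level, summed over the claims of level less than $k$, total at most $1-\eta/2$. Also, all sizes sum to at most $a$. So the claims of level at most $l$ have total size at most $(1-\eta/2)l$. If a term was omitted from our sum, this remains true for small $\eta$, since that claim has level $a+\Omega(k)$.

We meet the claims in increasing order of level. For a $Y$-seed, we reserve $a_i+\rho k$ vertices of $N_i$. For a group, we embed its shrubs between its reserved set and the unreserved part of $L$. At level $l$, at most $(1-\eta/2)l+3\xi k\le l-\Omega(k)$ vertices of $L$ are taken, so this is possible.

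\smallskip\noindent\emph{Step 4.} For each residual group, in decreasing order of $\theta_i$, reserve $(1-\theta_i)b_i+\rho k$ vertices of $N_i\cap L$. After the turn of $i$, the number of vertices of $L$ taken is at most
\[
a+3\xi k-\sum_h(1-\theta_h)a_h+\sum_{h\text{ up to }i}(1-\theta_h)b_h\ \le\ a+3\xi k+(1-\theta_i)(b-\eps'k),
\]
where $h$ runs over the $X$-seeds in $I$. If $*$ is present, the inequality follows from $a_*,b_*\ge\eps'k$. Otherwise it follows from $\sum b_h\le b-\eps'k$. By~\eqref{room}, we have at least $(1-\theta_i)\eps'k/2-4\xi k>0$ vertices to spare. If $*$ is present and $\theta_*\le1/2$, we can therefore reserve $2\eps_1k$ extra vertices for $*$, where $\eps_1:=\eps'/10$.

\smallskip\noindent\emph{Step 5.} Embed each residual group, and the shrubs of each $Y$-seed in $I$, between its reserved set and the unreserved part of $G^\circ$. The reserved sets lie in $L$, so their vertices have degree at least $(1-\sqrt\delta)k$ in $G^\circ$.

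Apart from the extra vertices, at most $(1+\xi)k$ vertices are ever taken. From this we may subtract the number of $Y$-leaves that are not in residual groups. If $*$ is absent or $\theta_*>1/2$, there are at least $\eps'k/3$ such leaves, and so~\eqref{sit} holds throughout.

Otherwise, let $A$ be the set reserved for the residual group of $*$. This group contains at least $\eps'k/2-o(k)$ vertices of $X$, and as many $Y$-leaves.

Suppose first that $A$ spans at least $\eps_1^2k^2$ edges. We begin with those shrubs of the group that are richest in $Y$-leaves, choosing shrubs with $\eps_1^2k/4+o(k)$ vertices in $T_0$. We embed them between $A$ and $A$. This saves at least $\eps'\eps_1^2k/10$ leaves, which is much more than $\sqrt\delta k$. We release the part of $A$ that is no longer needed, and finish as before.

Now suppose that $A$ spans fewer edges. We release $2\eps_1k$ vertices of $A$, including all those with more than $2\eps_1k$ neighbours in $A$, and we embed this group last. The other groups have room, because its vertices in $X$ are still missing. The group itself has room, because each vertex of $A$ has at least $\eps'k/4$ non-neighbours in $A$, and these were counted as taken.
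\end{proof}

\section{Blocks}

A \emph{block} is a pair of sets $P\subseteq L$ and $Q\subseteq S$ with $|P|=a+o(k)$ and $|Q|=b+o(k)$, such that $N_Q(x)\approx Q$ for all $x\in P$, and $N(v)\approx P$ for all $v\in Q$. A vertex $x\in L$ is \emph{central} if $N_L(x)\approx P$ and $N_S(x)\approx Q$ for some block $(P,Q)$.

\begin{lemma}\label{tight}
Consider an unsuccessful placement in which the seeds present have $\sum\alpha_i=1$, and each major seed has surplus $o(1)$. If $\alpha_X=0$, assume also that $|F|=o(k)$.

Then $z_i$ is central for each major $X$-seed $i$. For each major $Y$-seed $i$, there is a block $(P,Q)$ with $N_L(z_i)\approx P$. If $\alpha_X=0$, almost all vertices of $P$ are central for this block.
\end{lemma}

\begin{proof}
By Lemma~\ref{embed}, every major seed has cost $1$. By Lemma~\ref{cost}, every major seed has $d(z_i)=a+o(k)$. For major $X$-seeds, the same holds for almost all vertices of $N_S(z_i)$, and $\theta_i=1$.

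Run the procedure of Lemma~\ref{embed} with a single class. There are no residual groups, and Step~1 has $\Omega(k)$ vertices to spare. In Step~3, all levels are $a+o(k)$, and at most $a+3\xi k$ vertices of $L$ are taken. We may meet the claims in any order, and may choose $\xi$ after the last claim has been specified. Then only the last claim can fail.

Let $i$ be a major $X$-seed. Suppose that $\Omega(k^2)$ pairs $v,v'\in N_S(z_i)$ have $|N(v)\cup N(v')|\ge a+\Omega(k)$. Reserve a small linear number of disjoint such pairs for a still smaller linear group of shrubs of $i$, and let this group come last. In almost every unused pair, one vertex has $\Omega(k)$ neighbours that are neither used nor reserved. So the placement is successful, a contradiction. It follows that there is a block $(P,Q)$ with $Q\approx N_S(z_i)$.

If $\alpha_X=0$, let instead $i$ be a major $Y$-seed and put $P:=N_L(z_i)$. In both cases we may let the claim of $i$ come last. This shows the following, for all sufficiently small constants $c>0$.
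\begin{equation}\label{gain}
\parbox{0.82\textwidth}{We cannot begin by embedding shrubs of total order at most $ck$ which use $\Omega(k)$ fewer vertices of $P$ than they have vertices in $X$.}
\end{equation}
Every vertex of $L$ has at least $k/3$ neighbours in $G^\circ-P$. So if a major seed $j$ had $|N_L(z_j)\setminus P|=\Omega(k)$, we could violate~\eqref{gain} by embedding shrubs between $N_L(z_j)\setminus P$ and $V(G^\circ)\setminus P$. Hence $N_L(z_j)\approx P$ for all major seeds $j$. This proves the lemma if $\alpha_X>0$.

Now let $\alpha_X=0$. By Lemma~\ref{thick}, the shrubs of some major seed contain $\Omega(k)$ vertices of $X$ other than their roots. Suppose that $\Omega(k)$ vertices of $P$ have $\Omega(k)$ neighbours in $G^\circ-P$, each of degree $\Omega(k)$ in $G^\circ-P$. We put the roots of a small group of those shrubs on such vertices, and embed their branches outside $P$ by Lemma~\ref{step}. This violates~\eqref{gain}.

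So there is a set $Q\subseteq S$ of heavy vertices, each with $o(k)$ neighbours outside $P$, such that almost every $x\in P$ has $o(k)$ neighbours in $G^\circ-(P\cup Q)$. Let $\mu$ be the proportion of light vertices in $P$, and let $\bar\lambda$ be the mean of $\lambda_S$ on $P$. From~\eqref{hall} with $U=P$, and from the degrees of the vertices in $P$, we get
\[
|Q|+a(1-\sigma\mu)+a\bar\lambda/D-o(k)\ \le\ k\ \le\ |Q|+a(1-\mu)+D\mu+\bar\lambda+o(k).
\]
Hence $\mu=o(1)$, $\bar\lambda=o(k)$ and $|Q|=b+o(k)$. So $N(x)\approx P\cup Q$ for almost all $x\in P$, and deleting $o(k)$ vertices from $P$ and $Q$ gives the required block.
\end{proof}

For a block $(P,Q)$, let $P^*$ be the set of vertices of $L$ with at least $D$ neighbours in $Q$. Then $P\subseteq P^*$ and $P^*\approx P$.

\begin{lemma}\label{fill}
Let a subtree $T'$ of $T$ of order $o(k)$ be embedded in $G$. Suppose that only one of its vertices has neighbours outside $T'$, and that its image is adjacent to almost all of $Q$ if this vertex is in $X$, and to almost all of $P$ otherwise. Then $P^*$ has fewer than $|X\setminus V(T')|$ unused vertices. In particular, $|P^*|<a$.
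\end{lemma}

\begin{proof}
Suppose otherwise. Let $C$ be a large constant, and root $T_0$ in $X$. Each of its $\beta$ vertices in $Y$ has a child, and at most $2k/C$ vertices have degree greater than $C$. So at least $\beta-6k/C$ vertices of $X$ have degree at most $C$ in $T_0$, as do all their neighbours. By Lemma~\ref{thick}, for a small constant $c$ we can choose a set $X'$ of $ck$ such vertices whose closed neighbourhoods in $T_0$ are disjoint from each other and from $T'$.

Put each vertex of $Q$ into a set $Q'$ with probability $\eps/2$. We may assume that $|Q'|\le\eps k/2+o(k)$, and that each vertex of $P^*$ has at least $\eps D/4$ neighbours in~$Q'$.

Embed the rest of $T_0$, apart from $X'$ and its neighbours, greedily in $P$ and $Q\setminus Q'$. There are $\Omega(k)$ vertices to spare on both sides. Then map $X'$ to unused vertices of $P^*$. Each neighbour of $X'$ now has at least $\eps D/4-o(k)$ possible images in $Q'$, and there are at most $Cck$ such neighbours. So $T\subseteq G$.

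For the last statement, let $T'$ be a single vertex of $X$, mapped to $P$.
\end{proof}

The \emph{outside} $O$ of a block is the subgraph induced by $L\setminus P^*$ and by the vertices of $S$ that have at least $D/2$ neighbours in $L\setminus P^*$.

\begin{lemma}\label{out}
If almost all vertices of $P$ have $o(k)$ neighbours in $L\setminus P$, then all degrees in $O$ are at least $D/2$.
\end{lemma}

\begin{proof}
Apply~\eqref{hall} with $U=P^*$. The weights in $P\cup Q$ drop by at least $k-\sigma a-o(k)$ in total. The weight of any heavy vertex of $S\setminus V(O)$ drops by more than $1/2$. So there are at most $2\sigma a+o(k)$ such vertices outside $Q$. A vertex of $L\setminus P^*$ therefore has at least $(1-\sqrt\delta)k-a-D-2\sigma a-o(k)\ge k/4$ neighbours in~$O$.
\end{proof}

\section{Short trees}

Root $T$ at a vertex $v_0$ such that each component of $T-v_0$ contains at most $a/2$ vertices of $X$. Then $v_0\in V(T_1)$. Call $T$ \emph{long} if, for every fixed $\ell$, some vertex at depth $\ell$ has $\Omega(k)$ descendants in $X$. Otherwise call $T$ \emph{short}. The next lemma is used for both kinds of trees.

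\begin{lemma}\label{average}
Let $(x,y)$ be a random arc, with either distribution, and let $\omega=\omega(k)>0$. Suppose that $\E|\alpha_Xf(x)+\alpha_Yg(y)|=o(\omega)$. If $\alpha_Y>0$, suppose also that $O(\omega k|L|)$ arcs have $g(y)>0$, and that $\Pr(\tau\le g(y)\le1-\tau)=o(\omega)$ for every fixed $\tau>0$. Then $\alpha_X\E|f(x)|+\alpha_Y\E|g(y)|=o(\omega)$.
\end{lemma}

\begin{proof}
We may assume that $\alpha_X,\alpha_Y>0$. Let $y'$ be a second head for $x$, chosen independently. Then $\E|g(y)-g(y')|=o(\omega)$.

Fix $\tau<1/2$, and let $B$ be the set of heads with $g>1-2\tau$. These have $d>(a-1)/(2\tau)$, so $|B|=O(\tau\omega|L|)$. Consider the arcs with $g(y)>1-\tau$. If $x$ has fewer than $0.6k$ neighbours in $B$, then $y'\notin B$ with probability at least $1/3$. So such arcs have probability $o(\omega)$. By~\eqref{hub}, at most $5k|B|$ others remain.

Hence the positive part of $g(y)$ has mean $O(\tau\omega)+o(\omega)$, where the implied constant does not depend on $\tau$. So this mean is $o(\omega)$. Lemma~\ref{mean} now gives $\E|g|=o(\omega)$, and then $\E|f|=o(\omega)$.
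\end{proof}

For the rest of this section, suppose that $T$ is short. Then the major seeds have bounded depth. Also $\alpha_0=0$. Indeed, otherwise Lemma~\ref{balls}(a) would allow us to walk down $T_1$ for any fixed number of steps, always keeping $\Omega(k)$ vertices of $X\cap V(T_1)$ below us.

Let $K$ be the subtree spanned by $v_0$ and the major seeds. It has $O(J)$ vertices. Consider any embedding of $K$ with $X$ in $L$ and $Y$ on heavy vertices. It extends greedily to $T_1\cap T_0$, which has order $o(k)$. This gives a placement with $|F|=o(k)$, which is unsuccessful because $T\not\subseteq G$.

\begin{lemma}\label{exact}
If each major seed has surplus $o(1)$ in such a placement, then each major seed has surplus at most $0$ for large $k$.
\end{lemma}

\begin{proof}
Suppose that $s_i>0$, and let $(P,Q)$ be the block that Lemma~\ref{tight} gives for $i$.

For any major seed $j$, at least $a_j/2$ vertices of $X$ lie in shrubs whose order is at most $2k/a_j$ times their number of vertices in $X$. So for $1\le m=o(k)$, seed $j$ has an \emph{$m$-family}: at most $m$ shrubs, each meeting $X$, which have total order $o(k)$ and contain at least $m$ vertices of $X$. We shall apply Lemma~\ref{fill} to a seed together with such a family.

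We first check that Lemma~\ref{out} applies. If $\alpha_X=0$, this is part of Lemma~\ref{tight}. Otherwise, suppose that some $x\in P$ has $\Omega(k)$ neighbours in $L\setminus P$. Put a major $X$-seed on $x$, and embed an $(a-|P^*|)$-family outside $P^*$ by Lemma~\ref{step}. This contradicts Lemma~\ref{fill}.

Let $i$ be a $Y$-seed, and put $m:=a-|P^*\setminus\{z_i\}|$. Since $g(z_i)>0$, we have $d(z_i)\ge a$. So $z_i$ has at least $m$ neighbours in $L\setminus P^*$. We root an $m$-family at these and embed it in $O$. This contradicts Lemma~\ref{fill}.

Let $i$ be an $X$-seed, and put $m:=a-|P^*|$. Since $z_i$ is heavy and $p(z_i)<1$, fewer than $b$ of its neighbours in $S$ have $d<a$. So at least $a$ of its neighbours lie in $L$ or have $d\ge a$. At least $m$ of these avoid $P^*$, and we put the roots of an $m$-family on them. Each root in $S$ has at least $m$ neighbours in $L\setminus P^*$.

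Map the children of the roots in $S$ to $L\setminus P^*$ for as long as possible. Then embed in $O$ everything that lies below a vertex mapped to $L\setminus P^*$. At least $m$ vertices of $X$ now lie outside $P^*$. This is clear if no child is left over. Otherwise $m$ vertices of $L\setminus P^*$ were occupied by roots or children, and each of these accounts for a different vertex of $X$ outside $P^*$.

Embed the rest of the family greedily, with $X$ in $L$ and $Y$ on heavy vertices outside $P^*$. This again contradicts Lemma~\ref{fill}.
\end{proof}

The average surplus may be arbitrarily small. In the next proof we therefore measure all errors against the mean absolute surplus.

\begin{lemma}\label{islong}
The tree $T$ is long.
\end{lemma}

\begin{proof}
Suppose that $T$ is short. Give $v_0$ an auxiliary parent, and map this edge to a uniformly random arc. Map each further vertex of $K$ to a random neighbour of the image of its parent, chosen uniformly from $L$ for $X$, and from the heavy vertices for $Y$. Every edge is mapped to a uniformly random arc, and the same distribution arises if we start from any other edge. Given the image of any one vertex, the map is injective with probability $1-O(J^2/D)=1-o(1)$.

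Summing over the major seeds, put
\[
h:=\sum\alpha_is_i,\qquad u:=\sum\alpha_i|s_i|,\qquad\omega:=\E u.
\]
By Lemma~\ref{mean}, $\E h>0$, and so $\omega>0$. Lemmas~\ref{embed} and~\ref{exact} give three facts, uniformly for all injective maps.
\begin{enumerate}
\item[(i)] $h\le o(1)$.
\item[(ii)] For a fixed major $Y$-seed $i$ and fixed $\tau>0$, if $\tau\le s_i\le1-\tau$, then $h\le-\alpha_i\tau+o(1)$.
\item[(iii)] For a fixed major seed $i$ there is a constant $\eta_i>0$ such that $s_i>0$ implies $u\ge\eta_i$.
\end{enumerate}

Seeds in the same colour class have identically distributed surpluses. So (iii), applied to one seed of each class, gives $\Pr(s_i>0)=O(\omega)$ uniformly in $i$. By (i), for injective maps the positive part of $h$ is at most the sum of $\min\{\alpha_i,o(1)\}$ over the seeds with $s_i>0$. This has mean $o(\omega)$. The other maps also contribute $o(\omega)$. Since $\E h>0$, we obtain
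\begin{equation}\label{flat}
\E|h|=o(\omega).
\end{equation}

Take a deepest major seed, and choose its image again, independently. By~\eqref{flat}, its surplus changes by $o(\omega)$ in mean. In other words, two vertices of its class at distance $2$ in a random map have surpluses that differ by $o(\omega)$ in mean. By the triangle inequality, the same holds at any bounded distance.

If the other class contains major seeds, take a deepest one, and choose its image and the images of all its descendants again. The contribution of the first class to $h$ changes by $o(\omega)$ in mean. So~\eqref{flat} gives the same conclusion for the second class.

As $K$ has bounded diameter, we may now replace each $s_i$ in~\eqref{flat} by the surplus of the corresponding end of the initial arc $(x,y)$. Thus $\E|\alpha_Xf(x)+\alpha_Yg(y)|=o(\omega)$. The other hypotheses of Lemma~\ref{average} follow from (iii), and from (ii) and~\eqref{flat}. That lemma gives $\omega=o(\omega)$, a contradiction.
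\end{proof}

\section{Long trees}\label{long}

In this section we use the balanced distribution. We first show that any positive proportion of the arcs can host the seeds.

\begin{lemma}\label{place}
Let $\mathcal E$ be a set of arcs of probability $\Omega(1)$. Then there is an unsuccessful placement with all $X$-seeds on tails and all $Y$-seeds on heads of arcs in $\mathcal E$. If $\alpha_0=0$, then $|F|=o(k)$.

If seed $0$ is present, success is understood to include joining its shrubs to their neighbours in $T$. Lemmas~\ref{embed} and~\ref{tight} hold for this placement in that sense.
\end{lemma}

\begin{proof}
Degrees and random walks refer to $G^\circ$. Let $C$ be a large constant. By~\eqref{hub}, all but a small proportion of the vertices of $L$ have degree at most $Ck$, and have at least $k/4$ heavy neighbours of degree at most $Ck$. Keep only the arcs with such tails.

View $\mathcal E$ as a bipartite graph. Repeatedly delete a vertex whose degree in it is less than $c$ times its degree in $G^\circ$. For a small constant $c$, there remain $\Omega(k|L|)$ arcs. Let $L'$ be the set of their tails. If $\alpha_0=0$, we embed $T_1\cap T_0$ greedily in $\mathcal E$ and are done. So let $\alpha_0>0$.

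Choose a set $W\subseteq V(T_1)$ of size $O(J)$, containing $v_0$ and all seeds, with the following properties. Each component of $T_1-W$ has order at most $k/J$ and has at most two neighbours in $W$. If it has two, they are at distance at least~$10$. To find $W$, repeatedly cut off minimal subtrees of order greater than $k/J$, add last common ancestors, and then add the short paths between chosen vertices.

Let $q(u,w)$ be the probability that the random walk from $u$ is at $w$ after two steps. Choose $x\in L'$ uniformly, and take independent random walks $xvw$ and $xv'$. There are two cases.

\medskip\noindent\textbf{Dense case.} \emph{For every $\rho\to0$, with probability $1-o(1)$ both $q(x,w)$ and $q(v',v)$ are at least $\rho/k$.}

Let $\rho\to0$ slowly, and put $M:=\{w:q(x,w)\ge\rho/k\}$, so that $|M|\le k/\rho$. The walks with middle vertex outside $M$ contribute $o(1/k)$ to $q(v',v)$ in mean. So we can fix $x$ with two properties. Almost all $v\in N(x)$ have almost all their neighbours in $M$, and almost all pairs $v,v'\in N(x)$ have at least $\rho k$ common neighbours in $M$. Call such pairs \emph{linked}.

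Sampling $M$ with probability $\rho^2$, we find a set $R$ of size $O(\rho k)$ in which every linked pair has at least $\rho^3k/2$ common neighbours.

Consider the heads $v$ with $(x,v)\in\mathcal E$ that are linked to almost all of $N(x)$. There are $\Omega(k^2)$ arcs of $\mathcal E$ between $M$ and these heads. So they contain a subgraph of minimum degree $\Omega(\rho k)$. Add to $W$ all neighbours in $T_1$ of $W\cap X$. By Lemma~\ref{balls}(b), we can embed $T[W]$ in this subgraph.

Let $F$ consist of $R$ and the image of $W$. Place seed $0$ on $x$, and let its shrubs be the components of $T_1-W$, with $Y$ in the role of the class of the roots. Each of them is attached to at most two vertices of $W$, both in $Y$.

The proofs of Lemmas~\ref{embed} and~\ref{tight} embed a shrub of seed $0$ only in situation~\eqref{sit}, with $A\subseteq N(x)$. It remains to show that we can then embed it with its attachments. By the form of $B$ and the choice of $x$, there is a bipartite graph $H$ of unused vertices, with sides in $A$ and $B$, that has $O(k/\rho)$ vertices and $\Omega(k^2)$ edges. We may assume that its vertices on the $A$-side have degree at most $k$ in $H$, and are linked to the image $z$ of each attachment. Let $R_z$ be the set of unused neighbours of $z$ in $R$.

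Repeatedly apply the following rules. Delete from $R_z$ a vertex with fewer than $\rho^4k$ neighbours on the $A$-side. Delete from the $A$-side a vertex with fewer than $\rho^3k/4$ neighbours in some $R_z$. Delete from $H$ a vertex of degree less than $\rho^2k$. The second rule is applied $O(\rho^2k)$ times, so $H$ loses only $o(k^2)$ edges.

Now embed the shrub greedily from the top. Its vertex adjacent to an attachment $z$ goes to $R_z$, and all its other vertices go to $H$, with $Y$ on the $A$-side. We also embed the $Y$-leaves at the vertices in $R$. By Lemma~\ref{balls}(b), these leaves and the vertices used in $R$ number $o(\rho^4k)$ in total. So success would give $T\subseteq G$.

\medskip\noindent\textbf{Sparse case.} \emph{For some $\rho\to0$, with probability $\Omega(1)$ one of $q(x,w)$ and $q(v',v)$ is less than $\rho/k$.}

We claim that there is a set $\mathcal W$ of walks of length $4$ from $L'$ to $L'$ with two properties. Their probabilities, summed over all starting vertices, total $\Omega(|L|)$. Those with any two given ends have total probability $O(\rho/k)$.

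If $q(x,w)$ is small with probability $\Omega(1)$, we join two such walks $xvw$ at $w$, and use the Cauchy--Schwarz inequality. If $q(v',v)$ is small with probability $\Omega(1)$, we may also require that $v$ and $v'$ have a small constant proportion of their neighbours in $L'$. We then extend $v'xv$ into $L'$ at both ends. In both cases the second property follows from reversibility, since the ends have degree at most $Ck$ and all degrees are at least $D$. We may assume that $\mathcal W$ is closed under reversal.

Let $H_1:=\mathcal E$, and let $H_2$ consist of the arcs from $L'$ to heads of degree at most $Ck$. We regard the heads of $H_1$ and $H_2$ as separate copies. Decreasing $c$, we may assume that each tail has at least $ck$ arcs in each graph. Repeatedly delete a head with fewer than $c'k$ arcs, a tail that has lost $ck/2$ arcs, or a tail from which the walks of $\mathcal W$ to remaining tails have probability less than $c'$. This lowers the total probability of $\mathcal W$ by $O(c'|L|)$. So for a small constant $c'$ something remains. Renaming constants, we may assume that $H_1$ and $H_2$ have minimum degree at least $ck$, and that $\mathcal W$ has probability at least $c$ from each tail.

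These graphs are robust in the following sense, for a small constant $c'$.
\begin{equation}\label{robust}
\parbox{0.82\textwidth}{If we remove vertices whose degrees in $G^\circ$ sum to at most $Vk^2$, then removing $O(Vk)$ tails and some heads restores minimum degree $c'k$ in $H_1$ and $H_2$.}
\end{equation}
Indeed, apply the first two deletion rules, and suppose they remove $n_1$ tails and $n_2$ heads. Then $n_2ck/2\le2Vk^2+2Ckn_1$ and $n_1ck/2\le2Vk^2+c'kn_2$. This gives $n_1=O(Vk)$.

We now embed all of $T_1$ from the top, starting with the first component of $T[W]$ in $H_1$. In each round we embed one component of $T_1-W$, and the component of $T[W]$ below it, if there is one. The vertices embedded using $H_2$ form the \emph{bulk}. All others will be within distance $5$ of $W$, so there are $o(k)$ of them.

Let $\zeta\to0$ slowly, and slow $J$ down so that $\rho J/\zeta^2\to0$. Call a vertex \emph{exposed} if the random walk of length $4$ from it meets the current bulk with probability greater than $\zeta$. Call it \emph{stale} if more than a proportion $\zeta$ of its neighbours are exposed. By reversibility, the exposed and the stale vertices have degree sum $O(k^2/\zeta^2)$.

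Certain vertices, of degree sum $O(Jk^2/\zeta^2)$, will be \emph{protected}. At the start of each round, we remove the bulk and all exposed, stale and protected vertices from the original $H_1$ and $H_2$, and apply~\eqref{robust}. The remaining vertices are \emph{live}.

Each vertex of $W$ will be mapped to a live vertex $z$. At that moment we fix its \emph{start sets}. If it is in $X$, we take $\{z\}$. If it is in $Y$, we take a set of $c'k$ live neighbours of $z$ in $H_1$. If it is a seed, we also take its set $N_i$, which we can choose with at most $\zeta k$ exposed vertices because $z$ is not stale.

For each start set, consider the walk of length $4$ from a random vertex of it. We protect all vertices of degree at most $Ck$ that it visits with probability at least $\zeta^2/k$. The walk then meets the bulk of later rounds with probability $O(\zeta^2)$. It meets the bulk of earlier rounds with probability $O(\zeta)$, and it enters any set of size $o(k)$ with probability $o(1)$. So at all times it meets a used vertex other than $z$ with probability $o(1)$.

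Consider a round, and let $z$ be the image of the vertex of $W$ above the component. If that vertex is in $X$, put $x:=z$. Otherwise map the top vertex of the component to a typical unused vertex $x$ of the first start set. The walks of $\mathcal W$ from $x$ that end in a tail which is not live have probability $O(\rho J/\zeta^2)=o(1)$. So with probability at least $c/2$, the walk of length $4$ from $x$ continues through unused vertices and ends in a live tail.

For $1\le j\le4$, let $V_j$ be the set of unused vertices from which the last $4-j$ steps achieve this with probability at least $c/2^{j+1}$. Then $x$ has $\Omega(k)$ neighbours in $V_1$, each vertex of $V_j$ has $\Omega(k)$ neighbours in $V_{j+1}$, and $V_4$ consists of live tails. We embed the next four levels greedily in $V_1,\dots,V_4$, and the rest of the component in the live part of $H_2$. The component of $T[W]$ below it goes to the live part of $H_1$.

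At the end, the image $F$ of $T_1$ is negligible, because the sets $N_i$ are start sets. This gives the required placement, with seed $0$ absent.
\end{proof}

\begin{lemma}\label{central}
Almost all vertices of $L$ are central.
\end{lemma}

\begin{proof}
Put $h:=\alpha_Xf(x)+\alpha_Yg(y)$. Suppose that $h\ge\eta$ with probability $\Omega(1)$, for a constant $\eta>0$. Among these arcs, choose a set $\mathcal E$ of probability $\Omega(1)$ on which $f$ and $g$ vary by less than $\eta/2$. Then Lemmas~\ref{place} and~\ref{embed} contradict each other. As $h$ is bounded and $\E h>0$, it follows that $\E|h|=o(1)$.

If $\alpha_Y>0$, the same argument with the last sentence of Lemma~\ref{embed} shows that $\Pr(\tau\le g(y)\le1-\tau)=o(1)$ for each fixed $\tau>0$. So Lemma~\ref{average} applies with $\omega=1$. Hence $\alpha_Xf(x)$ and $\alpha_Yg(y)$ are $o(1)$ for almost all arcs.

Apply Lemma~\ref{place} to any set of such arcs of probability $\Omega(1)$. All major seeds have cost at most $1$. By Lemma~\ref{embed}, the seeds present must have $\sum\alpha_i=1$. So Lemma~\ref{tight} applies. Since the set was arbitrary, the conclusion of that lemma holds for almost all arcs.

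If $\alpha_X>0$, this says that almost all tails are central. If $\alpha_X=0$, it says that for almost all arcs, the head has only $o(k)$ neighbours in $L$ that are not central. As there are $O(|L|)$ heads, almost all tails are central in this case too.
\end{proof}

It remains to show that two blocks are close to each other, and to use both.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(P_x,Q_x)$ be the block of a central vertex $x$. The vertices of $P_x$ have degree $k$. So by Lemma~\ref{central}, for almost all $x$, almost all vertices of $P_x$ are central. We consider only such $x$, and delete the other vertices from $P_x$. Then each vertex $x'\in P_x$ has $N_S(x')\approx Q_x$ and $N_L(x')\approx P_x$. Two of these blocks that intersect therefore agree up to $o(k)$ vertices.

Take a maximal family of disjoint such blocks. Their sets $P^*$ cover almost all of $L$, so there are $\Omega(|L|/k)$ of them. Lemma~\ref{out} applies to each. Distances below refer to $G^\circ$.

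We claim that for each block, some vertex of $L\setminus P^*$ is within distance $2$ of $P^*$. Suppose not, and choose $x\in P^*$ with $\lambda(x)$ minimal. Move $P^*$ to $S$. The weight of each heavy neighbour of $x$ drops from $1$ to $0$, and the weights of the light vertices drop by at least $\sigma|P^*|\lambda(x)/D\ge\lambda(x)$ in total. So the total weight drops by at least $k$. But $\kappa|P^*|\le k$ by Lemma~\ref{fill}, which contradicts~\eqref{hall}.

By Lemma~\ref{out}, each block thus has at least $D/2$ vertices of $L\setminus P^*$ within distance $4$ of $P^*$. Only $o(|L|)$ vertices of $L$ lie in no set $P^*$. So there are two blocks $(P_1,Q_1)$ and $(P_2,Q_2)$ such that $P_1^*$ and $P_2^*$ are within distance $8$.

Let $u_0u_1\dots u_l$ be a shortest path from $P_1^*$ to $P_2\setminus P_1^*$, so that $l\le10$. Let $O$ be the outside of the first block. All of $u_1,\dots,u_l$ lie in $O$, except that $u_1$ may instead be a vertex of $S$ with at least $D/2$ neighbours in $P_1^*$.

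By Lemma~\ref{islong}, there is a path of length $\lceil500/\delta\rceil$ from $v_0$ to a vertex with $\Omega(k)$ descendants in $X$. It has a segment of $21$ vertices, with both ends in $X$ and avoiding $v_0$, which together with its side branches has fewer than $D/10$ vertices. The part of $T$ below the segment contains $\Omega(k)$ vertices of $X$, and at most $a/2$ of them.

Map the segment, from the top, along $u_0\dots u_l$, and continue it inside the nearly complete graph on $P_2\setminus P_1^*$. Embed the side branches at vertices of $O$ greedily in $O$. Embed the other side branches, and then the part of $T_0$ above the segment, greedily in the first block, with $X$ in $P_1$ and $Y$ in $Q_1$. Finally, embed the part of $T_0$ below the segment in the second block in the same way.

We use at most $a-\Omega(k)$ vertices of $P_1$, at most $a/2+D/10$ vertices of $P_2$, and at most $\beta+D/10$ vertices of each of $Q_1$ and $Q_2$. So all the greedy steps are possible, and $T\subseteq G$. This contradiction proves the theorem.
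\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
On a conjecture of Loebl.
In \emph{Graph Theory, Combinatorics, and Algorithms}, pages 1135--1146. Wiley, New York, 1995.

\bibitem{C}
O.~Cooley.
Proof of the Loebl--Koml\'os--S\'os conjecture for large, dense graphs.
\emph{Discrete Math.}, 309:6190--6228, 2009.

\bibitem{EFLS}
P.~Erd\H os, Z.~F\"uredi, M.~Loebl, and V.~T. S\'os.
Discrepancy of trees.
\emph{Studia Sci. Math. Hungar.}, 30:47--57, 1995.

\bibitem{six}
J.~Hladk\'y, J.~Koml\'os, D.~Piguet, M.~Simonovits, M.~Stein, and E.~Szemer\'edi.
The approximate Loebl--Koml\'os--S\'os conjecture I--IV.
\emph{SIAM J. Discrete Math.}, 31:945--1148, 2017.

\bibitem{HP}
J.~Hladk\'y and D.~Piguet.
Loebl--Koml\'os--S\'os conjecture: dense case.
\emph{J. Combin. Theory Ser. B}, 116:123--190, 2016.

\bibitem{KPR}
T.~Klimo\v sov\'a, D.~Piguet, and V.~Rozho\v n.
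A version of the Loebl--Koml\'os--S\'os conjecture for skewed trees.
arXiv:1802.00679.

\bibitem{PS5}
D.~Piguet and M.~Stein.
The Loebl--Koml\'os--S\'os conjecture for trees of diameter $5$ and for certain caterpillars.
arXiv:0712.3382.

\bibitem{PS}
D.~Piguet and M.~Stein.
An approximate version of the Loebl--Koml\'os--S\'os conjecture.
\emph{J. Combin. Theory Ser. B}, 102:102--125, 2012.

\bibitem{P}
A.~Pokrovskiy.
Hyperstability in the Erd\H os--S\'os conjecture.
arXiv:2409.15191.

\bibitem{RS}
O.~Riordan and A.~Scott.
A short proof of the Erd\H os--S\'os conjecture.
arXiv:2609.15893.

\bibitem{Z}
Y.~Zhao.
Proof of the $(n/2-n/2-n/2)$ conjecture for large $n$.
\emph{Electron. J. Combin.}, 18:P27, 2011.

\end{thebibliography}

\end{document}
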